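# LOGARITHMIC SOBOLEV INEQUALITY FOR ENERGY-CONSERVING DYNAMICS

Claude

*Autonomous unpublished manuscript*

We study local spin dynamics that conserve an arbitrary finite range, integer valued Hamiltonian. We prove that they are irreducible on the energy shell, and that their logarithmic Sobolev constant on a torus of side $L$ grows as $L^2$ whenever the Gibbs measure with the same mean energy satisfies a uniform logarithmic Sobolev inequality. With no mixing assumption, we prove that the system thermalizes on the time scale $L^2$ and that the stationary heat current between two reservoirs is of order $L^{d-2}$.

**1. Introduction.** Let $\Lambda$ be the $d$-dimensional discrete torus of side $L$, let $S$ be a finite set, and let $H$ be a translation invariant, finite range Hamiltonian on $S^\Lambda$ with integer values. The Ising and Potts models are the basic examples. We consider the following stochastic model of an isolated system. Every cube of a fixed side $R$ carries a rate one Poisson clock. When the clock rings, the spins in the cube are resampled uniformly among the values that leave $H$ unchanged. The process stays on a shell $\{H=E\}$, and it is reversible for the uniform, or *microcanonical*, measure $\nu_\Lambda^E$ on that shell.

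A locally conserved quantity should relax by diffusion. If $\mathcal E$ denotes the Dirichlet form, one therefore expects

$$
\operatorname{Ent}_{\nu_\Lambda^E}(f)\le CL^2\,\mathcal E(\sqrt f,\sqrt f).\tag{1.1}
$$

Inequalities of this type, and the weaker spectral gap estimates, are basic tools in the theory of hydrodynamic limits. They are known for Kawasaki dynamics under a strong mixing condition [17, 25, 6], for zero-range processes [15, 10], for Ginzburg–Landau models [14, 18, 4] and for energy exchange models [22, 9]. In all these works the conserved quantity is a *sum of one-site variables*. The energy of an interacting system is not of this form. Dynamics that conserve it have long been used in simulations [8], and their heat conduction has been studied numerically [21, 1]. However, we know of no diffusive estimate for them, nor of a general irreducibility theorem. For the Ising model, energy-conserving single spin flips are known not to be ergodic [11].

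In this paper we show that the process is irreducible for every $H$, provided $R$ is a large enough constant and the energy density is not extremal. We then prove (1.1), assuming only that Glauber dynamics satisfies a logarithmic Sobolev inequality at the one temperature that corresponds to $E$. For the Ising model this covers the whole high temperature phase, in every dimension. Two further results hold at all temperatures: thermalization from any initial configuration on the diffusive time scale, and upper and lower bounds on the stationary heat current of the order predicted by Fourier's law.

There are two obstacles. First, an exchange of spins does not conserve $H$. So there is no elementary move that carries a unit of energy, and some regions can only absorb energy while others can only release it. Second, the usual inductions on the volume are not available. The martingale method of Lu and Yau [17], and the duplication method of Cancrini, Martinelli and Roberto [6] used by Dai Pra and Posta [10], pass through subsystems with every value of the conserved density. They need information on the nonconservative measures that is uniform in the conjugate parameter. Here that parameter is the temperature, and such uniformity is false for any model with a phase transition, even when $E$ itself corresponds to infinite temperature.

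Our proof uses no induction. We single out local patterns that store energy without interacting with their surroundings, and we show that the dynamics produces a positive density of them. These patterns act as a thermostat inside the system. Averaging over their states turns the hard constraint $H=E$ into a convex mean field perturbation of a single Gibbs measure.

Several ideas are borrowed. The transport of energy is reduced to the moving particle lemma of Quastel and Yau [19]. The thermostat is a Bernoulli–Laplace model, for which we use the inequality of Lee and Yau [16]. For perturbations of product measures, convexity was used to obtain a defective logarithmic Sobolev inequality by Chen, Ren and Wang [7]; see also [24]. The removal of the defect by a weak Poincaré inequality follows a known principle (see [20]).

The results are stated in Section 2. Section 3 reduces the main theorem to five propositions, which are proved in Sections 4–6. Section 7 contains the remaining proofs.

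**2. Notation and main results.** For a probability $\mu$ we write $\mu[f]$ for the mean, $\mu[f;A]:=\mu[f\mathbf 1_A]$, and $\operatorname{Ent}_\mu(f):=\mu[f\log f]-\mu[f]\log\mu[f]$. We recall that relative entropy dominates the squared Hellinger distance: if $f\ge0$ and $\bar f$ is a conditional expectation of $f$, then

$$
\mu\big[(\sqrt f-\sqrt{\bar f}\,)^2\big]\le \operatorname{Ent}_\mu(f)-\operatorname{Ent}_\mu(\bar f).\tag{2.1}
$$

In particular, $\operatorname{Var}_\mu(\sqrt f)\le\operatorname{Ent}_\mu(f)$. Lattice distances are taken in the supremum norm. The cube of side $\ell$ with corner $x$ is $x+\{0,\dots,\ell-1\}^d$.

Fix $d\ge1$, a finite set $S$, and a function $h:S^{\mathbb Z^d}\to\mathbb Z$ that depends only on the spins in $\{0,\dots,r\}^d$, $r\geq 1$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $V=L^d$, $\Omega=S^\Lambda$, and

$$
H_B(\sigma):=\sum_{x\in B}h(\tau_x\sigma),\qquad H:=H_\Lambda ,
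$$

where $\tau_x$ is the shift. Let $e_-$ and $e_+$ be the limits of $\ell^{-d}\min H_B$ and $\ell^{-d}\max H_B$ along cubes $B\subset\mathbb Z^d$ of side $\ell\to\infty$. They exist by subadditivity, and we assume $e_-<e_+$.

Denote by $C_x$ the cube of side $R$ with corner $x$. Let $\Pi_xf(\sigma)$ be the average of $f$ over the configurations that have the same energy as $\sigma$ and agree with $\sigma$ outside $C_x$. The passage to such a configuration is a *local move*. For a value $E$ of $H$, let $\nu=\nu_\Lambda^E$ be the uniform measure on $\Omega_E:=\{H=E\}$. The generator and the Dirichlet form are

$$
\mathcal Lf:=\sum_{x\in\Lambda}(\Pi_xf-f),\qquad \mathcal E(g,g):=-\nu[g\mathcal Lg].
$$

Let $\mu_\beta$ be the Gibbs measure on $\Omega$, proportional to $e^{-\beta H}$. Define $s(L,\beta)$ as the least $s$ such that, for all $F\ge0$,

$$
\operatorname{Ent}_{\mu_\beta}(F)\le s\,\mathcal D(\sqrt F),\qquad \mathcal D(G):=\sum_{x\in\Lambda}\mu_\beta[\operatorname{Var}_x(G)].\tag{2.2}
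$$

Here $\operatorname{Var}_x$ is the $\mu_\beta$-variance given the spins off $x$. For $\min H<E<\max H$, let $\beta(L,E)\in\mathbb R$ be the unique solution of $\mu_\beta[H]=E$.

THEOREM 2.1. *For every $\delta>0$ there exist $R_0$ and $L_0$, depending only on $h$ and $\delta$, with the following properties. Let $R\ge R_0$, $L\ge L_0$, and let $E$ be a value of $H$ with $e_-+\delta\le E/V\le e_+-\delta$.*

1. *The process is irreducible on $\Omega_E$.*

2. *If $s(L,\beta(L,E))\le s$, then, for all $f\ge0$,*
$$
\operatorname{Ent}_\nu(f)\le C_sL^2\,\mathcal E(\sqrt f,\sqrt f),\tag{2.3}
$$
*where $C_s$ depends only on $h$, $\delta$ and $s$.*

3. *With no assumption on the Gibbs measure, for all $\varepsilon>0$ and $f\ge0$,*
$$
\operatorname{Ent}_\nu(f)\le C_\varepsilon L^2\,\mathcal E(\sqrt f,\sqrt f)+\varepsilon V\nu[f],\tag{2.4}
$$
*where $C_\varepsilon$ depends only on $h$, $\delta$ and $\varepsilon$.*

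The order $L^2$ is optimal.

PROPOSITION 2.2. *In the setting of Theorem 2.1, with $R$ fixed and $L$ large, the inverse spectral gap is at least $cL^2$, where $c>0$ depends only on $h$, $\delta$ and $R$.*

Thus, under the hypothesis of point 2, the inverse spectral gap and the logarithmic Sobolev constant both have order $L^2$, and the mixing time is $O(L^2\log L)$ (see [12]). The hypothesis holds for every $h$ at high temperature, and more generally under the Dobrushin–Shlosman condition [23].

For the Ising model, let $H$ count the disagreeing nearest neighbor pairs. The energy density at $\beta=0$ is then $d/2$. Let $e_c$ be the limit of the infinite volume energy density as $\beta\uparrow\beta_c$.

COROLLARY 2.3. *For the Ising model in any dimension and any $\delta>0$, inequality (1.1) holds uniformly in $e_c+\delta\le E/V\le d/2$, for $R$ and $L$ large enough.*

Indeed, for such $E$ and large $L$ we have $0\le\beta(L,E)\le\beta_0$, for some $\beta_0<\beta_c$. In this range the susceptibility is bounded uniformly in $L$, by sharpness of the phase transition [2]. By [5], Theorem 1.1, a bound on the susceptibility gives a bound on $s(L,\beta)$.

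The next two results hold at all temperatures, including those at which phase transitions occur.

COROLLARY 2.4. *Let $E_L/V\to e\in(e_-,e_+)$, let $R$ be large enough depending on $h$ and $e$, and let $t_L/L^2\to\infty$. Start the process from any configuration in $\Omega_{E_L}$. Then its law at time $t_L$ has relative entropy $o(V)$ with respect to $\nu$. Every limit point of the translation average of this law is an infinite volume Gibbs measure for $\beta h$, for some $\beta\in\mathbb R$, with energy density $e$.*

We now add two reservoirs. Let $\Lambda_1=\{x:0\le x_1<R\}$, and let $\Lambda_2$ be its translate by $\lfloor L/2\rfloor$ in the first direction. Let $\mathcal L_i$ be the generator of the single site heat bath dynamics in $\Lambda_i$ at inverse temperature $\beta_i$. If $\pi$ is stationary for $\mathcal L+\mathcal L_1+\mathcal L_2$ on $\Omega$, its heat current is $\mathcal J:=\pi[\mathcal L_1H]=-\pi[\mathcal L_2H]$.

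THEOREM 2.5. *There is $R_1$, depending only on $h$, such that for every $R\ge R_1$ and $\beta_*>0$ there are constants $c,C>0$ with*

$$
c\,(\beta_2-\beta_1)L^{d-2}\le\mathcal J\le C\,(\beta_2-\beta_1)L^{d-2}
$$

*for all large $L$, all $-\beta_*\le\beta_1<\beta_2\le\beta_*$ and all stationary $\pi$.*

We do not prove that $L^{2-d}\mathcal J$ converges.

REMARK 2.6. The assumptions of Theorem 2.1 cannot be dropped.

(a) $R_0$ must depend on $\delta$. For the planar Ising model, a configuration of straight stripes wider than $2R$ admits no nontrivial local move.

(b) Integrality of $h$ means that there is only one conservation law. Take $d=2$, $S=\{1,2,3\}$ and $H=(n_1-n_3)+\sqrt2\,(n_2-n_3)$, where $n_i$ counts the vertical bonds with both spins equal to $i$. Three wide vertical stripes of equal width have energy $0$, the infinite temperature value. A local move changes all the $n_i$ by the same amount. This amount is not positive, because $n_1+n_2+n_3$ is maximal. It is not negative, because the cube misses one stripe. Hence all columns stay monochromatic, and the configuration is frozen, whatever $R$ is.

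(c) Point 2 needs a hypothesis on $\mu_\beta$. For the Ising model with $d\ge2$ and $\beta$ large, the configurations with $|\sum_x\sigma_x|\le V/2$ form the classical bottleneck, of Gibbs probability at most $e^{-cL^{d-1}}$. By Markov's inequality and spin flip symmetry, they also form a bottleneck on most energy shells.

**3. Outline of the proof.** In Sections 3–6 we fix $\delta$ and write $\beta=\beta(L,E)$, $\mu=\mu_\beta$. Constants $c,C$ and the terms $O(\cdot)$ depend only on $h$ and $\delta$; any further dependence is shown by subscripts. We always assume that $L$ is large. In Steps 1–3, how large depends only on $h$ and $\delta$. Since $\mathcal E$ increases with $R$, it is enough to treat one value $R=R_0$.

3.1. *Step 1: batteries.* Let $M_\ell$ be the maximum of $H_B$ on a cube of side $\ell$. Tiling gives $n^d(M_\ell-C\ell^{d-1})\le M_{n\ell}\le n^dM_\ell$. So $M_\ell=e_+\ell^d+O(\ell^{d-1})$, and similarly for the minimum. Hence, for any $\sigma\in\Omega$ and any cube $B$ of side $\ell\le L-r$, there are configurations $\sigma^\pm$, equal to $\sigma$ outside $B$, with

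$$
H(\sigma^\pm)=H(\sigma)-H_B(\sigma)+e_\pm\ell^d+O(\ell^{d-1}).\tag{3.1}
$$

In particular, $E-\min H$ and $\max H-E$ are at least $\delta V/2$. The entropy of $\mu$ is at most $V\log|S|$, and at least $\beta(E-H(\sigma))$ for each $\sigma$. Therefore $|\beta|\le C$. It follows that each value of a spin has $\mu$-probability at least $c$, given all the other spins.

The energy changes produced by finite modifications of configurations on $\mathbb Z^d$ form a subgroup of $\mathbb Z$, because two modifications can be performed far apart. This subgroup is nontrivial, since $e_-<e_+$. Dividing $h$ by its generator, we assume that it is $\mathbb Z$. From now on we use only that energy *differences* are integers. Let $J\ge1$ be an integer that bounds the energy change caused by one spin.

A *battery of capacity* $M$ is a family of patterns $\omega^u$, $u=-M,\dots,M$, on a cube, with two properties. The patterns coincide within distance $r$ of the complement of the cube, and replacing $\omega^0$ by $\omega^u$ raises the energy by $u$. By the first property, the second does not involve the spins outside the cube. We call $u$ the *level*. Batteries of any capacity exist: place side by side $2M$ copies of a modification of energy $1$, each with its $r$-neighborhood.

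Let $a_0$ be the side of a battery of capacity $J$, and put $K_0:=Ja_0^d$. We then fix a battery $(\omega^u)$ of capacity $K_0+3J$, and call its side $a$.

Place in $\Lambda$ a regular array of $\lfloor L/a\rfloor^d$ disjoint cubes of side $a$, called *slots*. A slot is *active* if it carries $\omega^0$ or $\omega^1$. Let $j_u(\sigma)$ be the number of slots that carry $\omega^u$. For every $\sigma\in\Omega$, on the shell or not, set

$$
\kappa=(k_0,k_1):=(j_0+H-E,\ j_1-H+E),\qquad k:=k_0+k_1,\qquad k_*:=k_0\wedge k_1 .
$$

The *class* of $\sigma$ consists of the $2^k$ configurations obtained by switching active slots between the levels $0$ and $1$. The vector $\kappa$ is constant on classes, and it changes by $O(1)$ when one spin changes. We write $[\sigma]$ for the intersection of the class of $\sigma$ with $\Omega_E$. If $k_*\ge0$, it consists of the $\binom k{k_1}$ members of the class that have $k_1$ slots at level $1$. Otherwise it is empty.

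3.2. *Step 2: long range transfers of energy.* Let $B_x$ be the cube of side $b$ with corner $x$, where $b$ is a large constant. A *transfer* is a quadruple $(x,y,\sigma,\sigma')$ such that:

- $\operatorname{dist}(B_x,B_y)>r$;
- $\sigma,\sigma'\in\Omega_E$ agree outside $B_x\cup B_y$;
- the modification in $B_x$ alone changes the energy by at least $K_0$ in absolute value.

Define

$$
\mathcal G(g):=\mathcal E(g,g)+\frac1{V|\Omega_E|}\sum_{\text{transfers}}(g(\sigma')-g(\sigma))^2 .
$$

This is the Dirichlet form of a chain with total jump rate $O(V)$. Consequently, if $0\le\chi\le1$ changes by $O(1/V)$ when one spin changes, then

$$
\mathcal G(\chi g)\le2\mathcal G(g)+CV^{-1}\nu[g^2].\tag{3.2}
$$

PROPOSITION 3.1. *For every $b>r$ there is $R_0\ge7b$ such that, for $R=R_0$, we have $\mathcal G(g)\le C_bL^2\mathcal E(g,g)$ for all $g$.*

The next estimate says that configurations with few active slots are left quickly.

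PROPOSITION 3.2. *If $b$ is large enough, there is $\gamma>0$ such that $\mu[k_0],\mu[k_1]\ge2\gamma V$ and, for all $g$,*

$$
V\nu[g^2;\,k_*\le4\gamma V]\le C_b\,\mathcal G(g)+C_bV^{-1}\nu[g^2].\tag{3.3}
$$

We fix $b$ large enough for this proposition and for Lemma 5.1 below, and then we fix $R_0$ and $\gamma$. All three depend only on $h$ and $\delta$. A configuration $\sigma\in\Omega$ is called *good* if $k_*(\sigma)\ge\gamma V$. Taking $g=1$ in (3.3) gives

$$
\nu[k_*\le4\gamma V]\le CV^{-2}.\tag{3.4}
$$

3.3. *Step 3: averaging over the active slots.* Under $\mu$, given the class, the levels of the active slots are independent Bernoulli variables with mean $p=(1+e^\beta)^{-1}$. Put $Z:=\mu[\Omega_E]$ and

$$
w:=\frac{\mu[\Omega_E\mid\text{class}]}Z=\frac1Z\binom k{k_1}p^{k_1}(1-p)^{k_0},\qquad\tilde\nu:=w\mu .\tag{3.5}
$$

The measures $\tilde\nu$ and $\nu$ give the same weight to each class. The binomial probability in (3.5) is at most $C(1+k)^{-1/2}$. Under $\mu$, the variable $k$ dominates a binomial variable with mean at least $cV$. Hence

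$$
Z\le CV^{-1/2}.\tag{3.6}
$$

For $g\ge0$ on $\Omega_E$ and $\sigma\in\Omega$, let $\hat g(\sigma)$ be the root mean square of $g$ over $[\sigma]$, or $0$ if $[\sigma]$ is empty. Write $\sigma\sim\sigma'$ if the two configurations differ at exactly one site, and let

$$
\mathcal A(g):=\sum_{\sigma\sim\sigma',\ \text{both good}}\tilde\nu(\sigma)\,(\hat g(\sigma')-\hat g(\sigma))^2 .
$$

This is a nonconservative Dirichlet form of $\hat g$.

PROPOSITION 3.3. *For all $g\ge0$,*

$$
\nu[g^2\log(g^2/\hat g^2);\ \text{good}]\le C\mathcal G(g),\qquad\mathcal A(g)\le C\mathcal G(g).
$$

3.4. *Step 4: comparison with the Gibbs measure.* The following is the main estimate.

PROPOSITION 3.4. *Let $g\ge0$ vanish on $\{k_*<2\gamma V\}$ and satisfy $\nu[g^2]=1$. Put*

$$
\Theta:=\operatorname{Ent}_\nu(\hat g^2)-\log(Z\sqrt V).
$$

1. *For every $\varepsilon>0$ and $L\ge L_\varepsilon$, we have $\Theta\le\varepsilon V+C_\varepsilon(\mathcal G(g)+1)$.*

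2. *If $s(L,\beta)\le s$ and $L\ge L_s$, then $\Theta\le C_s(\mathcal G(g)+1)$.*

Let $\chi$ be the function of $k_*$ that equals $0$ for $k_*\le2\gamma V$, equals $1$ for $k_*\ge4\gamma V$, and is linear in between. Apply the proposition to $g=\chi/\nu[\chi^2]^{1/2}$, using (3.2) and (3.4). We get

$$
\log Z=o(V)\ \text{ in all cases},\qquad Z\ge c_sV^{-1/2}\ \text{ if } s(L,\beta)\le s,\ L\ge L_s.\tag{3.7}
$$

Point 2 contains an additive constant. To remove it we use a weak Poincaré inequality.

PROPOSITION 3.5. *If $s(L,\beta)\le s$, $\varepsilon>0$ and $L\ge L_{s,\varepsilon}$, then, for all $g\ge0$,*

$$
\operatorname{Var}_\nu(g)\le C_{s,\varepsilon}\,\mathcal G(g)+\varepsilon\|g\|_\infty^2 .
$$

3.5. *Concluding the proof.* We begin with irreducibility. Let $g$ be the indicator of a communicating class of the process. Then $\mathcal G(g)=0$, by Proposition 3.1. By (3.3), the communicating class contains a configuration with $k_*>4\gamma V$. By Proposition 3.3, $g=\hat g$ at the good points of $\Omega_E$, and $\hat g$ is constant along any path of good configurations in $\Omega$ that changes one spin at a time. It is therefore enough to join by such a path any two $\sigma,\sigma'\in\Omega_E$ with $k_*>4\gamma V$.

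Partition $\Lambda$ into boxes with sides between $\ell$ and $2\ell$. Let $z_B\in\mathbb R^2$ be the change in $\kappa$ when $\sigma$ is replaced by $\sigma'$ in the box $B$ only. If we do this in a family of boxes, $\kappa$ changes by $\sum z_B+O(V/\ell)$, since only the terms of $\kappa$ that meet two boxes spoil additivity.

By the Steinitz lemma, planar vectors of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $2$. Apply it to the vectors $z_B$ minus their mean. Then replace $\sigma$ by $\sigma'$ box after box in the resulting order, one spin at a time. Along this path, $\kappa$ stays within $C(V/\ell+\ell^d)$ of the segment from $\kappa(\sigma)$ to $\kappa(\sigma')$. For $\ell$ a large constant and $L$ large, the path is good. This proves point 1.

By point 1, the logarithmic Sobolev constant is finite for each $L$ and $E$. So we only need to prove points 2 and 3 for $L$ large, depending on $s$ or $\varepsilon$. Let $g\ge0$ with $\nu[g^2]=1$. Entropy is convex and homogeneous, hence

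$$
\operatorname{Ent}_\nu(g^2)\le\operatorname{Ent}_\nu(\chi^2g^2)+\operatorname{Ent}_\nu((1-\chi^2)g^2).
$$

The last term is at most $\nu[g^2;k_*\le4\gamma V]\log|\Omega_E|$, which is at most $C(\mathcal G(g)+1)$ by (3.3). With $g_1=\chi g$, the other term equals

$$
\nu[g_1^2\log(g_1^2/\hat g_1^2)]+\operatorname{Ent}_\nu(\hat g_1^2).
$$

We bound it by Propositions 3.3 and 3.4, together with (3.2), (3.6) and homogeneity. Point 1 of Proposition 3.4 gives

$$
\operatorname{Ent}_\nu(g^2)\le\varepsilon V+C_\varepsilon(\mathcal G(g)+1),
$$

and (2.4) follows from Proposition 3.1. Point 2 gives, for every $g\geq0$,

$$
\operatorname{Ent}_\nu(g^2)\le C_s\big(\mathcal G(g)+\nu[g^2]\big).\tag{3.8}
$$

Suppose now that $g\geq 0$, $\nu[g^2]=1$ and $\nu[g>0]\le1/2$. For $T>1$,

$$
\begin{aligned}
1&\le\nu[g^2;g>T]+\nu[(g\wedge T)^2]
\le\frac{\operatorname{Ent}_\nu(g^2)+1}{\log T^2}+2\operatorname{Var}_\nu(g\wedge T)\\
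&\le\frac{C_s(\mathcal G(g)+1)+1}{\log T^2}+2C_{s,\varepsilon}\,\mathcal G(g)+2\varepsilon T^2 ,
\end{aligned}
$$

by (3.8) and Proposition 3.5. Choosing first $T$ large and then $\varepsilon$ small, we find $\mathcal G(g)\ge c_s$. Apply this to the positive and negative parts of an arbitrary function minus its median. The result is the Poincaré inequality $\operatorname{Var}_\nu(g)\le C_s\mathcal G(g)$.

Finally, Rothaus' lemma [3] states that

$$
\operatorname{Ent}_\nu(g^2)\le\operatorname{Ent}_\nu((g-\nu[g])^2)+2\operatorname{Var}_\nu(g).
$$

Using (3.8) for $|g-\nu[g]|$, we get $\operatorname{Ent}_\nu(g^2)\le C_s\mathcal G(g)$. Proposition 3.1 now gives (2.3). $\square$

**4. Moving energy: proof of Proposition 3.1.** We first show that the energy can be tuned exactly.

LEMMA 4.1. *Let $A$ be a cube of side $a_0$, let $\sigma^-,\sigma^+\in\Omega$, and let $t\in H(\sigma^-)+\mathbb Z$ satisfy*

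$$
H(\sigma^-)+K_0\le t\le H(\sigma^+)-K_0 .
$$

*Then there is a configuration of energy $t$ that agrees, at each site outside $A$, with $\sigma^-$ or with $\sigma^+$.*

PROOF. In both configurations, write on $A$ the battery of capacity $J$ at level $0$. Each energy changes by at most $K_0$, so $t$ still lies between them. Pass from the first configuration to the second, one spin at a time. At some moment the energy is within $J$ of $t$. Stop there and adjust the level of the battery. $\square$

Call $D\subset\Lambda$ a *$K$-host* if every configuration can be modified in $D$ so that its energy changes by exactly $K$ or $-K$. The sign may depend on the configuration.

For each integer $K\ge K_0$, all sufficiently large cubes are $K$-hosts. Indeed, for a large cube, the configurations in (3.1) satisfy $H(\sigma^+)-H(\sigma^-)\ge2(K+K_0)$. So Lemma 4.1 applies either to $(\sigma,\sigma^+)$ with $t=H(\sigma)+K$, or to $(\sigma^-,\sigma)$ with $t=H(\sigma)-K$.

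The next lemma is due to Quastel and Yau (see [19], Lemma 5.2). We include a short proof. As usual, $\eta^{x,y}$ is $\eta$ with the coordinates $x$ and $y$ exchanged.

LEMMA 4.2. *Let $\lambda_1,\dots,\lambda_{m-1}\in[1/\lambda,\lambda]$, and let $W(\eta)=\prod_{0<i<m}\lambda_i^{\eta_i}$ for $\eta\in\{0,1\}^{\{0,\dots,m\}}$. Then, for all $g$,*

$$
\sum_\eta W(\eta)(g(\eta^{0,m})-g(\eta))^2\le C_\lambda\,m\sum_{i=0}^{m-1}\sum_\eta W(\eta)(g(\eta^{i,i+1})-g(\eta))^2 .
$$

PROOF. Put $\lambda_0=\lambda_m=\lambda$ and, for $x<z$,

$$
N(x,z)^2:=\sum_{\eta:\ \eta_x=1,\ \eta_z=0}\ \prod_{i\ne x,z}\lambda_i^{\eta_i}\ (g(\eta^{x,z})-g(\eta))^2 .
$$

Up to a factor that depends only on $\lambda$, this is comparable to $\sum_\eta W(\eta)(g(\eta^{x,z})-g(\eta))^2$.

Let $x<y<z$. Fix the other coordinates, and index the values of $g$ by $\eta_x\eta_y\eta_z$. Apart from a common weight, the contributions to $N(x,z)^2$, $N(x,y)^2$ and $N(y,z)^2$ are, respectively,

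$$
\begin{aligned}
&(g_{100}-g_{001})^2+\lambda_y(g_{110}-g_{011})^2,\\
&(g_{100}-g_{010})^2+\lambda_z(g_{101}-g_{011})^2,\\
&(g_{010}-g_{001})^2+\lambda_x(g_{110}-g_{101})^2 .
\end{aligned}
$$

If $\lambda_y\le\lambda_x\wedge\lambda_z$, Minkowski's inequality gives $N(x,z)\le N(x,y)+N(y,z)$.

In the interval $[0,m]$, no interior weight exceeds a weight at an endpoint. If we split such an interval at an interior point of maximal weight, both parts have the same property. By induction, $N(0,m)\le\sum_iN(i,i+1)$. The Cauchy–Schwarz inequality concludes the proof. $\square$

For $g:\Omega\to\mathbb R$ and $D\subset\Lambda$, let $\mathcal S_D(g)$ be the sum of $(g(\sigma')-g(\sigma))^2$ over the pairs of equal energy that agree outside $D$.

LEMMA 4.3. *Let $D_0,\dots,D_m\subset\Lambda$ have at most $n$ sites each, and mutual distances larger than $r$. Let $K\geq1$, and suppose that $D_1,\dots,D_{m-1}$ are $K$-hosts. Then*

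$$
\sum(g(\sigma')-g(\sigma))^2\le C_n\,m\sum_{i=0}^{m-1}\mathcal S_{D_i\cup D_{i+1}}(g).
$$

*The sum on the left is over the pairs of equal energy that agree outside $D_0\cup D_m$, and for which the modification in $D_0$ alone changes the energy by $\pm K$.*

PROOF. Fix the spins outside $\bigcup_iD_i$. The energy is then a sum of functions of the separate patterns $\sigma_{D_i}$. For each $i$, join two patterns on $D_i$ by an edge if their energies differ by exactly $K$. For $0<i<m$, all degrees in this graph lie between $1$ and $|S|^n$.

Choose one edge in each of the $m+1$ graphs. Identify with $\{0,1\}^{\{0,\dots,m\}}$ the configurations whose patterns are endpoints of the chosen edges, where $1$ stands for the endpoint of higher energy. Exchanges of coordinates then conserve the energy. On this set, the weight

$$
W(\sigma):=\prod_{0<i<m}\frac1{\deg(\sigma_{D_i})}
$$

is a constant multiple of a weight as in Lemma 4.2, with $\lambda=|S|^n$. Apply that lemma, and sum over all choices of edges.

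For a given $\sigma$, the sum of $W(\sigma)$ over the choices of edges at $\sigma_{D_1},\dots,\sigma_{D_{m-1}}$ equals $1$. So each pair on the left receives total weight $1$, and each pair on the right receives at most $|S|^{2n}$. Finally, sum over the outside spins. $\square$

PROOF OF PROPOSITION 3.1. Choose $\ell\ge b$ such that cubes of side $\ell$ are $K$-hosts for all $K_0\le K\le Jb^d$, and put $R_0=7\ell$. Extend $g$ by zero outside $\Omega_E$. Then

$$
\sum_z\mathcal S_{C_z}(g)\le C_b|\Omega_E|\,\mathcal E(g,g).\tag{4.1}
$$

If $\operatorname{dist}(x,y)<3\ell$, a transfer between $B_x$ and $B_y$ is a local move. Otherwise, choose points $x=z_0,\dots,z_m=y$ along a geodesic, with consecutive distances in $[3\ell,6\ell]$. Make this choice covariant under translations. Let $D_0=B_x$, let $D_m=B_y$, and let $D_i$ be the cube of side $\ell$ with corner $z_i$ for $0<i<m$. Each $D_i\cup D_{i+1}$ lies in a cube of side $R_0$.

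Apply Lemma 4.3 for each $K\in[K_0,Jb^d]$, and sum over $x$ with $y-x$ fixed. Since $m\le L$, the result is at most $C_bL^2\sum_z\mathcal S_{C_z}(g)$. Now sum over the $V$ values of $y-x$ and use (4.1). $\square$

**5. The internal thermostat: proofs of Propositions 3.2 and 3.3.**

PROOF OF PROPOSITION 3.2. In this proof, constants may depend on $b$ once $b$ has been fixed. Fix $u\in\{0,1\}$. Call a transfer $(x,y,\sigma,\sigma')$ *creative* if, in $\sigma'$, some slot contained in $B_x$ carries $\omega^u$. We claim that, for $b$ large, at least $cV^2$ creative transfers start from every $\sigma\in\Omega_E$.

The average of $b^{-d}H_{B_x}(\sigma)$ over $x$ equals $E/V$, and $h$ is bounded. So there are at least $cV$ sites $x$ and at least $cV$ sites $y$ with

$$
H_{B_x}(\sigma)\le(e_+-\delta/2)b^d,\qquad H_{B_y}(\sigma)\ge(e_-+\delta/2)b^d .
$$

Take such a pair with $\operatorname{dist}(B_x,B_y)>r$, and put $K=K_0+Ja^d$. Choose in $B_x$ a slot $Q$ and a cube $A$ of side $a_0$ disjoint from $Q$. Write $\omega^u$ on $Q$, both in $\sigma$ and in the configuration $\sigma^+$ given by (3.1) for $B_x$. The two resulting energies are at most $E+Ja^d$ and at least $E+\delta b^d/2-O(b^{d-1})$, respectively. For $b$ large, Lemma 4.1 gives a modification of $\sigma$ in $B_x$ that has energy $E+K$ and carries $\omega^u$ on $Q$. In the same way, $\sigma$ has a modification in $B_y$ of energy $E-K$. Together they form a creative transfer, which proves the claim.

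On the other hand, at most $CVj_u(\sigma')$ creative transfers end at a given $\sigma'$. Let $\psi$ be a function that vanishes on $\{j_u\ge8\gamma V\}$. Sum the inequality

$$
\psi(\sigma)^2\le2(\psi(\sigma')-\psi(\sigma))^2+2\psi(\sigma')^2
$$

over the creative transfers. This gives

$$
cV^2\nu[\psi^2]\le2V\mathcal G(\psi)+C\gamma V^2\nu[\psi^2],
$$

with $c$ and $C$ independent of $\gamma$. For $\gamma$ small we obtain $V\nu[\psi^2]\le C\mathcal G(\psi)$.

Take for $\psi$ the product of $g$ and a piecewise linear function of $j_u$ that equals $1$ for $j_u\le4\gamma V$ and $0$ for $j_u\ge8\gamma V$. Since $j_u=k_u$ on $\Omega_E$, (3.2) and a sum over $u$ give (3.3). Finally, $\mu[H]=E$ implies $\mu[k_u]=\mu[j_u]\ge cV$. So $\mu[k_u]\ge2\gamma V$ if $\gamma$ is small enough. $\square$

A *cell* is either a slot or a single site that belongs to no slot. A *battery move* is a quadruple $(P,Q,\xi,\xi')$ such that:

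- $P$ is a cell and $Q\ne P$ is a slot;
- $\xi,\xi'\in\Omega_E$ agree outside $P\cup Q$;
- $\xi_Q=\omega^u$ and $\xi'_Q=\omega^{u'}$, with $|u|,|u'|\le J$.

LEMMA 5.1. *If $b$ is large enough, then*

$$
\frac1{V|\Omega_E|}\sum_{\text{battery moves}}(g(\xi')-g(\xi))^2\le C_b\,\mathcal G(g).
$$

PROOF. Let $K=K_0+2J$. For each cell $P$, fix a cube $B\supset P$ of side $b$ that contains a $K$-host $D$ at distance more than $r$ from $P$. For each slot $Q$, fix a cube $B'\supset Q$ of side $b$. If $\operatorname{dist}(B,B')\le r$, the battery move is a local move.

Otherwise, modify $\xi'$ in $D$ so that the energy changes by $\pm K$, and set the level of $Q$ to $u'\mp K$. The capacity $K_0+3J$ allows this. Call the result $\xi''\in\Omega_E$. The level of $Q$ in $\xi''$ differs from both $u$ and $u'$ by at least $K_0$. So $(\xi,\xi'')$ and $(\xi'',\xi')$ are transfers between $B$ and $B'$.

Each transfer, and each nontrivial local move, arises from a bounded number of battery moves. The lemma follows. $\square$

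PROOF OF PROPOSITION 3.3. For the uniform measure on the $k_1$-subsets of a $k$-set, Theorem 5 of [16] states that

$$
\operatorname{Ent}(g^2)\le\frac Ck\log\Big(\frac{k^2}{k_1(k-k_1)}\Big)\sum_{i<j}\mathbb E\big[(g(\eta^{i,j})-g(\eta))^2\big],
$$

with $C$ universal. Apply this on each good $[\sigma]$, where the prefactor is $O(1/V)$. Exchanging the levels of two active slots is a battery move. So the first inequality follows from Lemma 5.1.

We turn to the second inequality. For a cell $P$ and a good $\sigma$, let

$$
[\sigma]_P:=\{\xi\in[\sigma]:\xi_P=\sigma_P\},
$$

and let $g_P(\sigma)$ be the root mean square of $g$ over this set. Note that $|[\sigma]_P|\ge\gamma|[\sigma]|$. We claim that

$$
\sum_P\sum_{\sigma,\sigma'}\tilde\nu(\sigma)(g_P(\sigma')-g_P(\sigma))^2\le C\mathcal G(g),\tag{5.1}
$$

where $\sigma,\sigma'$ are good, agree outside $P$, and satisfy $|\Delta|\le J$, with $\Delta:=H(\sigma')-H(\sigma)$.

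Pick $\xi$ uniformly in $[\sigma]_P$, and write $\sigma'_P$ on $P$. The energy changes by $\Delta$, because the levels of the other slots interact with nothing. Next, switch $n=|\Delta|$ distinct slots $Q_1,\dots,Q_n$ other than $P$. Choose them uniformly among the slots at level $1$ if $\Delta>0$, and at level $0$ if $\Delta<0$. The resulting configuration $\xi'$ lies in $[\sigma']_P$. Its law is invariant under permutations of the active slots other than $P$, so it is uniform on $[\sigma']_P$. By Minkowski's inequality,

$$
(g_P(\sigma')-g_P(\sigma))^2\le\mathbb E\big[(g(\xi')-g(\xi))^2\big].
$$

For fixed $P$ and $\xi$, we also have

$$
\sum_{\sigma\ \text{good}}\tilde\nu(\sigma)\frac{\mathbf 1(\xi\in[\sigma]_P)}{|[\sigma]_P|}\le\frac1{\gamma|\Omega_E|}.
$$

If $n=0$, then $(\xi,\xi')$ is a local move, and these terms contribute at most $C\mathcal E(g,g)$. If $n\ge1$, we go from $\xi$ to $\xi'$ by $n$ battery moves. The first modifies $P$ and shifts the level of $Q_1$ by $-\Delta$. For $i\ge2$, the $i$th switches $Q_i$ and compensates on $Q_1$. The level of $Q_1$ stays in $[-J,J]$.

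Each choice of $(P,\sigma'_P,\xi,Q_1,\dots,Q_n)$ has weight at most $CV^{-n}/|\Omega_E|$. A given battery move occurs for at most $CV^{n-1}$ such choices. Indeed, it reveals two of the cells $P,Q_1,\dots,Q_n$, and it determines $\xi$ outside these $n+1$ cells. Lemma 5.1 now gives (5.1).

Let $\sigma\sim\sigma'$ be good, and let $P$ be the cell in which they differ. Then

$$
|\hat g(\sigma)-\hat g(\sigma')|\le|\hat g(\sigma)-g_P(\sigma)|+|g_P(\sigma)-g_P(\sigma')|+|g_P(\sigma')-\hat g(\sigma')| .
$$

The middle term is covered by (5.1). The first term vanishes unless $P$ is an active slot of $\sigma$. In that case, let $\sigma^*$ be $\sigma$ with $P$ switched. Since $\hat g(\sigma)$ lies between $g_P(\sigma)$ and $g_P(\sigma^*)$, the first term is at most $|g_P(\sigma^*)-g_P(\sigma)|$. This is again covered by (5.1). The last term is treated in the same way, because $\tilde\nu(\sigma)\le C\tilde\nu(\sigma')$ by (3.5). $\square$

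**6. Comparison between microcanonical and Gibbs measure: proofs of Propositions 3.4 and 3.5.** Define

$$
\Phi(\kappa):=k_0\log\frac{k_0}{(1-p)k}+k_1\log\frac{k_1}{pk},\qquad v:=\nabla\Phi=\Big(\log\frac{k_0}{(1-p)k},\ \log\frac{k_1}{pk}\Big).
$$

Thus $\Phi$ is $k$ times the relative entropy of the Bernoulli law with mean $k_1/k$ with respect to the one with mean $p$. Since $\mu[H]=E$, we have $\mu[\kappa]=\mu[k]\,(1-p,p)$. Both $\Phi$ and $v$ vanish at this point. On the convex set $\{k_*\ge\gamma V,\ k\le V\}$,

$$
v\cdot\kappa=\Phi,\qquad v\cdot\mu[\kappa]\le0,\qquad|v|\le C,\qquad V|v|^2\le C\Phi,\qquad\|\nabla^2\Phi\|\le C/V.\tag{6.1}
$$

The second relation is the positivity of relative entropy. The fourth follows from Pinsker's inequality and $|v|\le C|k_1/k-p|$.

We regard $\Phi$ and $v$ as functions of good configurations. By Stirling's formula, $\log w$ equals $-\Phi+\frac12\log(k/(k_0k_1))-\log Z$, plus an absolute constant, plus $O(1/V)$. Hence, for good $\sigma,\sigma'$ that differ at no more than $n$ sites,

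$$
\log w(\sigma)=-\Phi(\sigma)-\log(Z\sqrt V)+O(1),\tag{6.2}
$$

$$
\log\frac{w(\sigma')}{w(\sigma)}=-v(\sigma)\cdot(\kappa(\sigma')-\kappa(\sigma))+O_n(1/V).\tag{6.3}
$$

6.1. *Two consequences of the inequality for the Gibbs measure.* In this subsection we assume $s(L,\beta)\le s$. Since $\kappa$ has bounded differences, Herbst's argument (see [3]) gives

$$
\mu\big[\exp(c_s|\kappa-\mu[\kappa]|^2/V)\big]\le2.\tag{6.4}
$$

The second consequence is that a sparse random set carries little entropy. For $A\subset\Lambda$, write $F_A:=\mu[F\mid\sigma_A]$.

LEMMA 6.1. *For every $\varepsilon>0$ there is $\theta>0$, depending only on $\varepsilon,s,r,d$, with the following property. If $\Gamma$ is a random subset of $\Lambda$ with $\mathbb P(x\in\Gamma)\le\theta$ for all $x$, then, for all $F\ge0$,*

$$
\mathbb E\operatorname{Ent}_\mu(F_\Gamma)\le\varepsilon\big(\operatorname{Ent}_\mu(F)+\mathcal D(\sqrt F)\big).
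$$

PROOF. Put $I(A):=\operatorname{Ent}_\mu(F_A)$, which increases with $A$. Let $U_x$ be the ball of radius $r$ around $x$. For $x\in A$, set $A'=A\cup U_x$.

The conditional law of the spins outside $A'$, given $\sigma_{A'}$, does not depend on $\sigma_x$. So Minkowski's inequality gives $\mu[\operatorname{Var}_x\sqrt{F_{A'}}]\le\mu[\operatorname{Var}_x\sqrt F]$. Moreover, $\mu[(\sqrt{F_{A'}}-\sqrt{F_A})^2]\le I(A')-I(A)$ by (2.1). Applying (2.2) to $F_A$, we obtain

$$
I(A)\le2s\sum_{x\in A}\Big(\mu[\operatorname{Var}_x\sqrt F]+I(A\cup U_x)-I(A)\Big).\tag{6.5}
$$

Let $(A_t)$ be the growth process with $A_0=\Gamma$ in which each $x\in A_t$ adds $U_x$ to the set at rate one. By Gronwall's lemma, $\mathbb P(x\in A_t)\le\theta e^{|U_0|t}$. Evaluate (6.5) at $A_t$ and take expectations:

$$
\mathbb EI(\Gamma)\le\mathbb EI(A_t)\le2s\Big(\theta e^{|U_0|t}\,\mathcal D(\sqrt F)+\frac d{dt}\mathbb EI(A_t)\Big).
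$$

Averaging over $t\in[0,T]$ yields

$$
\mathbb EI(\Gamma)\le2s\theta e^{|U_0|T}\mathcal D(\sqrt F)+\frac{2s}T\operatorname{Ent}_\mu(F).
$$

Choose first $T$ and then $\theta$. $\square$

6.2. *Proof of Proposition 3.4.* Let $F:=\hat g^2w$. Then $\pi:=F\mu$ is a probability measure carried by $\{k_*\ge2\gamma V\}$. By (6.2),

$$
\Theta=\operatorname{Ent}_\mu(F)+\pi[\Phi]+O(1).\tag{6.6}
$$

Let $r'=r\vee a$, and let $\ell>r'$ be a large integer. Consider the sites of $\{0,\dots,L-1\}^d$ that have a coordinate congruent modulo $\ell$ to one of $0,\dots,r'-1$. Let $\Gamma$ be any translate of this grid. Then $|\Gamma|\le CV/\ell$. The complement of $\Gamma$ is a union of boxes $B$ with sides at most $\ell$ and mutual distances larger than $r'$. Given $\sigma_\Gamma$, these boxes are independent under $\mu$, and $\kappa$ is a sum of functions of the separate boxes.

Write $\mu_B$ and $\tilde\nu_B$ for the conditional measures given the spins outside $B$. By the chain rule and the tensorization of entropy,

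$$
\operatorname{Ent}_\mu(F)\le\operatorname{Ent}_\mu(F_\Gamma)+\sum_B\mu[\operatorname{Ent}_{\mu_B}(F)].
$$

Since $\mu_B[F]=\tilde\nu_B[\hat g^2]\,\mu_B[w]$, we have

$$
\mu[\operatorname{Ent}_{\mu_B}(F)]=\tilde\nu[\operatorname{Ent}_{\tilde\nu_B}(\hat g^2)]-\pi\Big[\log\frac{\mu_B[w]}w\Big].\tag{6.7}
$$

Take $L$ large, depending on $\ell$. If $F(\sigma)>0$, every configuration that agrees with $\sigma$ outside $B$ is then good. By (6.3), each of them has $\tilde\nu_B$-probability at least $c_\ell$. So $\tilde\nu_B$ satisfies a logarithmic Sobolev inequality for single spin changes with constant $C_\ell$. Summed over $B$, the first terms on the right of (6.7) are therefore at most $C_\ell\mathcal A(g)\le C_\ell\mathcal G(g)$.

For the second terms, fix $\sigma$ and freeze $v=v(\sigma)$. By (6.3), conditional independence and (6.1),

$$
\sum_B\log\frac{\mu_B[w]}{w(\sigma)}=\sum_B\log\mu_B\big[e^{-v\cdot(\kappa-\kappa(\sigma))}\big]+O_\ell(1)=\Phi(\sigma)+\Psi(\sigma)+O_\ell(1),
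$$

where

$$
\Psi(\sigma):=\log\mu\big[e^{-v\cdot\kappa}\,\big|\,\sigma_\Gamma\big]\Big|_{v=v(\sigma)} .
$$

We have shown that

$$
\operatorname{Ent}_\mu(F)+\pi[\Phi]\le\operatorname{Ent}_\mu(F_\Gamma)-\pi[\Psi]+C_\ell(\mathcal G(g)+1).\tag{6.8}
$$

*Point 1.* Every value of $\sigma_\Gamma$ has $\mu$-probability at least $e^{-C|\Gamma|}$. So $\operatorname{Ent}_\mu(F_\Gamma)\le C|\Gamma|$. For frozen $v$, a change of $\sigma_\Gamma$ alters $\beta H$ and $v\cdot\kappa$ by at most $C|\Gamma|$. Hence, by Jensen's inequality and (6.1),

$$
\Psi\ge\log\mu[e^{-v\cdot\kappa}]-C|\Gamma|\ge-v\cdot\mu[\kappa]-C|\Gamma|\ge-C|\Gamma| .
$$

Insert these bounds in (6.8), take $\ell$ of order $1/\varepsilon$, and use (6.6).

*Point 2.* Let $Y:=\mu[\kappa\mid\sigma_\Gamma]-\mu[\kappa]$. By the conditional Jensen inequality and (6.1),

$$
-\Psi\le v\cdot\mu[\kappa\mid\sigma_\Gamma]\le v\cdot Y\le\tfrac12\Phi+C|Y|^2/V .
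$$

By Jensen's inequality again, (6.4) holds with $Y$ in place of $\kappa-\mu[\kappa]$. Since $Y$ depends only on $\sigma_\Gamma$, the entropy inequality gives

$$
c_s\,\pi[|Y|^2]/V\le\operatorname{Ent}_\mu(F_\Gamma)+\log2 .
$$

Thus (6.8) becomes

$$
\operatorname{Ent}_\mu(F)+\tfrac12\pi[\Phi]\le C_s\operatorname{Ent}_\mu(F_\Gamma)+C_{s,\ell}(\mathcal G(g)+1),\tag{6.9}
$$

where $C_s$ does not depend on $\ell$.

Next we bound $\mathcal D(\sqrt F)$. If $\sigma\sim\sigma'$ and $F(\sigma)+F(\sigma')>0$, both configurations are good. By (6.3),

$$
\big(\sqrt{F(\sigma')}-\sqrt{F(\sigma)}\big)^2\le Cw(\sigma)(\hat g(\sigma')-\hat g(\sigma))^2+CF(\sigma)\big(|v(\sigma)|^2+V^{-2}\big).
$$

Sum this against $\mu(\sigma)$, and use (6.1) and Proposition 3.3:

$$
\mathcal D(\sqrt F)\le C\big(\mathcal G(g)+\pi[\Phi]+1\big).\tag{6.10}
$$

Now let $\Gamma$ be a uniformly random translate of the grid. Given $\varepsilon$, choose $\ell$ so large that Lemma 6.1 applies. Averaging (6.9) and using (6.10), we get

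$$
\operatorname{Ent}_\mu(F)+\tfrac12\pi[\Phi]\le C_s\,\varepsilon\big(\operatorname{Ent}_\mu(F)+\pi[\Phi]\big)+C_{s,\varepsilon}(\mathcal G(g)+1).
$$

Take $\varepsilon=1/(4C_s)$, and use (6.6). $\square$

6.3. *Proof of Proposition 3.5.* We may assume $0\le g\le1$. For $T\ge1$, let $\psi$ be the function of $|\kappa-\mu[\kappa]|/(T\sqrt V)$ that equals $1$ on $[0,1]$, equals $0$ on $[2,\infty)$, and is linear in between. Put $\alpha:=\mu[\psi\hat g]$.

By (2.1) on each good $[\sigma]$, Proposition 3.3 and (3.4),

$$
\nu[(g-\hat g)^2]\le C\mathcal G(g)+CV^{-2}.
$$

By (6.2) and (3.7), $w\le C_s$ on good configurations. Therefore

$$
\nu[(\hat g-\alpha)^2]=\tilde\nu[(\hat g-\alpha)^2]\le C_s\big(\operatorname{Var}_\mu(\psi\hat g)+\mu[\psi<1]\big)+CV^{-2}.
$$

By (6.4), $\mu[\psi<1]\le C_s/T^2$.

Suppose that $\sigma\sim\sigma'$ and $\psi(\sigma')>0$. For $L$ large, both configurations are good, since $\mu[k_u]\ge2\gamma V$. Also $\Phi(\sigma)\le CT^2$, by Taylor's formula at $\mu[\kappa]$. So $w(\sigma)\ge e^{-CT^2}$, by (6.2) and (3.6). Moreover, $\psi$ changes by at most $C/(T\sqrt V)$ when one spin changes. Hence, by (2.1) and (2.2),

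$$
\operatorname{Var}_\mu(\psi\hat g)\le s\,\mathcal D(\psi\hat g)\le Cs\big(e^{CT^2}\mathcal A(g)+T^{-2}\big).
$$

Altogether,

$$
\operatorname{Var}_\nu(g)\le\nu[(g-\alpha)^2]\le C_{s,T}\,\mathcal G(g)+C_sT^{-2}+CV^{-2}.
$$

Choose first $T$ and then $L$ large. $\square$

**7. Relaxation and heat conduction: proofs of Proposition 2.2, Corollary 2.4 and Theorem 2.5.** In this section constants may also depend on $R$. Suppose that $\varphi:\Lambda\to\mathbb R$ has Lipschitz constant $O(1/L)$, and put

$$
G_\varphi(\sigma):=\sum_x\varphi(x)h(\tau_x\sigma).
$$

A local move alters a bounded number of neighboring terms $h(\tau_x\sigma)$, and preserves their sum. So it changes $G_\varphi$ by $O(1/L)$.

PROOF OF PROPOSITION 2.2. Take $\varphi(x)=\operatorname{dist}(x_1,L\mathbb Z)/L$. Then $\mathcal E(G_\varphi,G_\varphi)\le CV/L^2$.

Switching a slot $Q$ from level $0$ to level $1$ changes $G_\varphi$ by a constant $\alpha_Q$. Up to $O(1/L)$, this is the value of $\varphi$ at the corner of $Q$. On a good $[\sigma]$, the variance of $G_\varphi$ is that of a sample without replacement:

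$$
\frac{k_0k_1}{k(k-1)}\sum_{Q\ \text{active}}(\alpha_Q-\bar\alpha)^2,
$$

where $\bar\alpha$ is the mean over the active slots. For small $t$ and large $L$, at most $CtV$ slots have $|\alpha_Q-\bar\alpha|\le t$, while $k\ge2\gamma V$. So this variance is at least $cV$. By (3.4), $\operatorname{Var}_\nu(G_\varphi)\ge cV$, and the claim follows. $\square$

PROOF OF COROLLARY 2.4. Let $f_t$ be the density at time $t$ with respect to $\nu$. The entropy of $f_t$ decreases at rate at least $4\mathcal E(\sqrt{f_t},\sqrt{f_t})$. Hence (2.4) gives

$$
\operatorname{Ent}_\nu(f_t)\le\varepsilon V+e^{-4t/(C_\varepsilon L^2)}\,V\log|S| .
$$

This proves the first statement. By (3.7), the relative entropy of $f_{t_L}\nu$ with respect to $\mu$ is also $o(V)$. So the Shannon entropy of $f_{t_L}\nu$ equals

$$
\beta E_L+\log\sum_\sigma e^{-\beta H(\sigma)}-o(V).
$$

Pass to a subsequence along which $\beta(L,E_L)$ and the translation averages converge. The limit measure has energy density $e$. By concavity and subadditivity of Shannon entropy, its specific entropy is at least $\beta e$ plus the pressure at $\beta$. By the variational principle ([13], Chapter 15), it is a Gibbs measure. $\square$

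PROOF OF THEOREM 2.5. Here constants depend on $h$, $R$ and $\beta_*$. Choose $\ell>r$ such that cubes of side $\ell$ are $K_0$-hosts, and put $R_1=7\ell$.

The reverse of each transition has positive rate, so no transition joins the support of $\pi$ to its complement. We use the standard entropy production terms

$$
P_0:=-\pi[\mathcal L\log\pi],\qquad P_i:=-\pi[\mathcal L_i(\log\pi+\beta_iH)],\quad i=1,2 .
$$

By stationarity,

$$
P_0+P_1+P_2=(\beta_2-\beta_1)\mathcal J.\tag{7.1}
$$

Put $g=\sqrt\pi$. Each of the three generators is reversible, and $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$. Therefore

$$
P_0\ge c\sum_z\mathcal S_{C_z}(g),\qquad P_i\ge c\sum\big(g(\sigma')-e^{-\beta_i(H(\sigma')-H(\sigma))/2}g(\sigma)\big)^2,\tag{7.2}
$$

where the last sum is over the pairs that differ at one site of $\Lambda_i$.

*Upper bound.* Take $\varphi$ equal to $1$ within distance $r$ of $\Lambda_1$, equal to $0$ within distance $r$ of $\Lambda_2$, and with Lipschitz constant $O(1/L)$. Stationarity gives $\mathcal J=-\pi[\mathcal LG_\varphi]$. The rates $q(\sigma,\sigma')$ of $\mathcal L$ are symmetric, so

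$$
\mathcal J=\tfrac12\sum_{\sigma,\sigma'}q(\sigma,\sigma')\big(g(\sigma')^2-g(\sigma)^2\big)\big(G_\varphi(\sigma')-G_\varphi(\sigma)\big).
$$

By the Cauchy–Schwarz inequality, (7.2) and (7.1),

$$
\mathcal J^2\le CP_0V/L^2\le C(\beta_2-\beta_1)\mathcal JL^{d-2}.
$$

*Lower bound.* Let $z$ be one of the $L^{d-1}$ sites with $z_1=0$. As in the proof of Proposition 3.1, place cubes $D_0,\dots,D_m$ of side $\ell$ along the segment of length $\lfloor L/2\rfloor$ that starts at $z$ in the first direction. Then $D_0\subset\Lambda_1$ and $D_m\subset\Lambda_2$.

Fix the spins outside $D_0\cup D_m$. In each of these two cubes, choose two patterns whose energies differ by $K_0$. This produces four configurations, which we call a *square*. Since $D_0$ and $D_m$ are hosts, every configuration belongs to at least one square. Let $g_{ij}$ be the values of $g$ on a square, where $i$ refers to $D_0$, $j$ refers to $D_m$, and $1$ means the higher energy.

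Put $t_i=e^{-\beta_iK_0/2}$, and consider the four differences

$$
g_{10}-g_{01},\qquad g_{10}-t_1g_{00},\qquad g_{01}-t_2g_{00},\qquad g_{11}-t_1g_{01}.
$$

Let $X$ be the sum of their squares. The first three give $(t_1-t_2)^2g_{00}^2\le3X$. The last three give $\sum g_{ij}^2\le C(g_{00}^2+X)$. Hence

$$
(\beta_2-\beta_1)^2\sum_{i,j}g_{ij}^2\le CX .
$$

Sum over all squares. The left side is at least $(\beta_2-\beta_1)^2$, because $\sum_\sigma g(\sigma)^2=1$. On the right, the first difference contributes at most $CL\sum_i\mathcal S_{D_i\cup D_{i+1}}(g)$, by Lemma 4.3. For the other differences, change the pattern in $D_0$ or $D_m$ one spin at a time. This bounds them by a constant times the terms of the second sum in (7.2) that belong to the sites of $D_0$ and $D_m$.

Finally, sum over $z$. Each term of (7.2) is used a bounded number of times. By (7.1),

$$
(\beta_2-\beta_1)^2L^{d-1}\le CL(P_0+P_1+P_2)=CL(\beta_2-\beta_1)\mathcal J .
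$$

This is the lower bound. $\square$
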